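# Projection Formula for Disordered Superconducting Networks and the Existence of a Thermal Metal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Disordered superconductors of symmetry class D have long been predicted to conduct heat like a metal, even in two dimensions. We prove metallic lower bounds on the conductance for networks of Haar distributed orthogonal scatterers, in every dimension and for every number of channels. The tool is a projection formula that replaces each rotation invariant scatterer by a single one of its columns. It maps the zero-energy wave intensities, exactly in distribution, to the occupation numbers of a random walk in a Dirichlet environment. From this we derive a Thomson principle, which bounds a mean quantum resistance by the resistance of a classical resistor network. As examples we treat cubic lattices and the Chalker–Coddington lattice. For a cube of side $L$ with $N$ channels per link, the mean conductance is at least $(N-1)L^{d-2}-1$. We also show that the zero modes are extended for $d\ge3$.

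*Keywords: supersymmetry, projection formula, network models, class D, thermal metal, delocalization, Dirichlet environment*

## 1. Introduction

Network models were introduced by Chalker and Coddington [1] to describe the integer quantum Hall transition. A wave travels along directed links and is scattered at the nodes of a graph. Such models have since been set up for many symmetry classes of disordered metals and superconductors [2,3]. In class D, which has neither time-reversal nor spin-rotation symmetry, the scattering matrices at zero energy are real orthogonal. This class has attracted particular attention because scaling theory predicts a conducting phase in two dimensions, the *thermal metal* [4–6]. Vortex disorder has been argued to destroy the localized phases, and simulations support this picture [7–9].

The analytical evidence comes from perturbation theory for nonlinear sigma models and from the solution of quantum wires [10]. Rigorous results in higher dimensions concern other models. The unitary Chalker–Coddington model is localized far from its transition [11]. Two-dimensional random band matrices have exponentially large lower bounds on their localization length [12], but these do not reach arbitrary sizes at fixed band width. Quasi-diffusion is known for the three-dimensional $H^{2|2}$ sigma model [13], which is an effective model rather than a wave problem.

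Closest to our work is the exact mapping of class C networks to classical trails [14,15]. It gives certain averages, such as the mean conductance, and in two dimensions it describes insulators and the critical points between them. As far as we know, no such mapping was available for class D, and no size-independent lower bound on the conductance of a two-dimensional class D model had been proved. This is the problem we address.

Our formula resembles the projection formula of Kaymak, Kieburg and Guhr [16] for chiral random matrices. They enlarge an integral by equally many commuting and anticommuting variables, which leaves its value unchanged. Rotation invariance then moves the sources into one block, and the other block is integrated out. The weight of the reduced problem is thus a marginal of the enlarged weight, and no Fourier transform has to be computed. Following them, we allow arbitrary rotation invariant weights; our reduced weight is also a marginal, taken at all nodes of a network at once.

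In Sec. 2 we define the model, explain the idea and recall the facts on Dirichlet environments that we need. In Sec. 3 we derive the projection formula and our main result. For every finite network with Haar distributed nodes, the conductance $T$ satisfies

$$
\mathbb E\,\frac1{1+T}\le R,\qquad 
\mathbb P\Big(T\le \frac1{30R}\Big)\le \exp\Big(-\frac1{60R}\Big),
$$

where $R$ is the resistance of an explicit classical network on the same graph. In Sec. 4 we apply these bounds to lattices and study zero modes and the density of states. Section 5 summarizes the results and states what remains open. One interchange of limits is justified in Appendix A.

## 2. Main idea of the projection

### 2.1. Network models of class D

A *network* is a finite, connected, directed multigraph without loops. Its edges $e\in E$ are called *channels*. At each node $x$, the sets $\mathrm{in}(x)$ and $\mathrm{out}(x)$ of incoming and outgoing channels have the same size $n_x$. Such a graph is strongly connected and has an Euler circuit. All channels with the same tail $\ell^-$ and head $\ell^+$ form a *link* $\ell$, and $m_\ell$ denotes their number.

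Each node carries an independent matrix $O_x:\mathbb R^{\mathrm{in}(x)}\to\mathbb R^{\mathrm{out}(x)}$, Haar distributed on the full orthogonal group $\mathrm O(n_x)$. Physically, this is an array of chaotic superconducting dots [17] joined by ideal leads. The evolution operator is the orthogonal matrix $U=\bigoplus_xO_x$ on $\mathbb R^E$. States of zero energy solve $U\psi=\psi$.

To open the network, we choose a non-empty set of nodes as *terminals*. We put $M_x=0$ at the terminals, $M_x=O_x$ elsewhere, and $M=\bigoplus_x M_x$. An incoming wave $\varphi$ is a vector supported on the channels that leave the terminals. It produces the scattering state

$$
\psi=M\psi+\varphi. \tag{2.1}
$$

This equation almost surely has a unique solution. Indeed, $\det(1-M)$ is real analytic on each connected component of the product of the groups. Each component contains a choice of signed permutation matrices that route the channels along an Euler circuit. For this choice $M$ is nilpotent, so $\det(1-M)=1$.

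The scattering matrix $S$ sends $\varphi$ to the restriction of $\psi$ to the channels entering the terminals. It is orthogonal, because every other node conserves the norm. For two terminals $A$ and $B$, let $t$ be the block of $S$ from $\mathrm{out}(A)$ to $\mathrm{in}(B)$. The Landauer conductance is

$$
T=\operatorname{tr}t^{\mathsf T}t. \tag{2.2}
$$

We compare it with a classical resistance. Let

$$
\varrho(\alpha)=(\ln\Gamma)''(\alpha)=\sum_{k\ge0}\frac1{(\alpha+k)^2},\qquad \alpha_\ell=\frac{m_\ell}2 .
$$

We have $\varrho(\alpha)>1/\alpha$, and $\varrho(\alpha)<1/(\alpha-\frac12)$ for $\alpha>\frac12$. A *flow* $\theta$ is a real function on the links, of either sign. Its divergence at $x$ is the sum over the outgoing links minus the sum over the incoming ones. We define

$$
R=\min\Big\{\sum_\ell \varrho(\alpha_\ell)\,\theta_\ell^2\ :\ \operatorname{div}\theta=\delta_A-\delta_B\Big\}. \tag{2.3}
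$$

This is the resistance between $A$ and $B$ when each link is an ordinary resistor of size $\varrho(\alpha_\ell)\approx 2/m_\ell$.

### 2.2. Supersymmetry and the choice of a block

For $0<a<1$ and a source $b\in\mathbb R^E$, the solution of $\psi=aM\psi+b$ can be written as an integral with the weight

$$
\delta(\psi-aM\psi-b)\,\det(1-aM). \tag{2.4}
$$

The delta function is an integral over a second commuting vector, and the determinant is an integral over two Grassmann vectors. There are equally many variables of both kinds, and the total integral equals one for every $M$. This is the normalization used by Parisi and Sourlas [18]. It plays the role that the Cauchy-like integration theorem plays in Ref. [16].

Invariance allows us to rotate the incoming part of $\psi$ at each node onto the first axis. The delta function then sees only the first column of $M_x$. All other columns couple only to the Grassmann variables, and they drop out upon averaging. What remains is the marginal law of one column. Section 3.1 turns this into a proof, with ordinary determinants in place of Grassmann integrals. Averages of Jacobians over orthogonal groups have also been used in the study of Lyapunov exponents [19].

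### 2.3. Random walks in a Dirichlet environment

Consider a finite, strongly connected directed graph with weights $\alpha_\ell>0$. We call the weights *balanced* if the total incoming and outgoing weights agree at each node.

Let $\gamma_\ell$ be independent Gamma variables with shape $\alpha_\ell$ and scale one. Put $\gamma_x=\sum_{\ell^-=x}\gamma_\ell$ and $\omega_\ell=\gamma_\ell/\gamma_{\ell^-}$. The transition probabilities $\omega$ form independent Dirichlet vectors at the nodes, and they are independent of the totals $\gamma_x$. Let $q$ be the invariant probability of the Markov chain $\omega$. Then $w_x=q_x/\gamma_x$ is invariant for the jump process with rates $\gamma_\ell$.

We use the following published result.

> **Time reversal** (Sabot [20]; see also [21]). If the weights are balanced, the reversed probabilities $\check\omega_\ell=q_{\ell^-}\omega_\ell/q_{\ell^+}$, grouped according to the head $\ell^+$, are independent Dirichlet vectors with parameters $\alpha_\ell$.

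Parallel links are covered by subdividing them. Multiplying by the independent totals $\gamma_x$ shows that

$$
\check\gamma_\ell=\gamma_{\ell^+}\check\omega_\ell=\frac{w_{\ell^-}}{w_{\ell^+}}\,\gamma_\ell
\quad\text{are again independent Gamma}(\alpha_\ell)\text{ variables.} \tag{2.5}
$$

For a flow $\theta$, the variables $X=\sum_\ell\theta_\ell\ln\gamma_\ell$ and $\check X=\sum_\ell\theta_\ell\ln\check\gamma_\ell$ therefore have the same law. Moreover,

$$
\check X-X=\sum_x\operatorname{div}\theta(x)\ln w_x,\qquad 
\operatorname{Var}X=\sum_\ell\varrho(\alpha_\ell)\theta_\ell^2. \tag{2.6}
$$

Suppose that $|\lambda\theta_\ell|\le(1-\delta)\alpha_\ell$ for all $\ell$, with $0<\delta<1$. A second difference of $\ln\Gamma$ is bounded by its largest second derivative, and $\varrho(\delta\alpha)\le\delta^{-2}\varrho(\alpha)$. Hence

$$
\mathbb E e^{\lambda X}\,\mathbb E e^{-\lambda X}
=\prod_\ell\frac{\Gamma(\alpha_\ell+\lambda\theta_\ell)\Gamma(\alpha_\ell-\lambda\theta_\ell)}{\Gamma(\alpha_\ell)^2}
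\le \exp\big(\lambda^2\delta^{-2}\operatorname{Var}X\big). \tag{2.7}
$$

## 3. Projection formula for networks

We first derive the projection formula for arbitrary rotation invariant weights. We then specialize to Haar distributed nodes and deduce the bounds on the conductance.

### 3.1. Projection formula

In this subsection, the $M_x:\mathbb R^{\mathrm{in}(x)}\to\mathbb R^{\mathrm{out}(x)}$ are any independent real random matrices such that

$$
\|M_x\|\le1,\qquad M_xO\overset{d}{=}M_x\quad\text{for all }O\in\mathrm O(n_x). \tag{3.1}
$$

The image of a unit vector under $M_x$ has a law that does not depend on the vector. It is obtained by integrating the weight over all columns but one. Let $\mu_x$ be independent random vectors with these laws.

For $v\in\mathbb R^E$, write $v_x$ for the restriction to $\mathrm{in}(x)$. Define a nonlinear map $F$ by

$$
F(v)\big|_{\mathrm{out}(x)}=|v_x|\,\mu_x .
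$$

Since $|\mu_x|\le1$, this map is 1-Lipschitz. For $0<a<1$, each of the equations

$$
\psi=aM\psi+b,\qquad \chi=aF(\chi)+b \tag{3.2}
$$

has a unique solution, which is Lipschitz in $b$ with constant $1/(1-a)$.

Let $b$ first be an independent random vector with a Gaussian density $g$. The maps $v\mapsto v-aMv$ and $v\mapsto v-aF(v)$ are bi-Lipschitz bijections of $\mathbb R^E$. Outside the null set where some $v_x$ vanishes, $F$ has the derivative

$$
F'(v)=\bigoplus_x \mu_x\,v_x^{\mathsf T}/|v_x| .
$$

Both Jacobians are positive, because $\det(1-aK)>0$ for every real matrix with $\|K\|\le1$. Thus $\psi$ and $\chi$ have the densities

$$
\begin{aligned}
f_\psi(v)&=\mathbb E\big[g(v-aMv)\det(1-aM)\big],\\
f_\chi(v)&=\mathbb E\big[g(v-aF(v))\det(1-aF'(v))\big].
\end{aligned} \tag{3.3}
$$

Fix $v$ with all $v_x\ne0$. In each $\mathbb R^{\mathrm{in}(x)}$, choose an orthonormal basis whose first vector is $v_x/|v_x|$. Let $P$ be the orthogonal projection onto the span of these first vectors. Let $D$ be diagonal in this basis, with entry one on the first vectors and independent uniform signs on all others.

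By (3.1) we may replace $M$ by $MD$ in $f_\psi(v)$. The factor $g$ does not change, since $Dv=v$. The determinant is an affine function of each sign, since each sign enters only one column. Averaging over the signs therefore replaces them by zero:

$$
\mathbb E_D\det(1-aMD)=\det(1-aMP). \tag{3.4}
$$

For the fixed vector $v$, we may realize $\mu_x$ as $M_xv_x/|v_x|$. Then $Mv=F(v)$ and $MP=F'(v)$, so the two densities in (3.3) coincide.

Finally, let the variance of $g$ tend to zero and use the continuity in $b$. We obtain the projection formula. *Under the assumption (3.1), for every $0<a<1$ and every $b\in\mathbb R^E$, the solutions of (3.2) satisfy*

$$
\boxed{\ \psi\overset{d}{=}\chi\ } \tag{3.5}
$$

*as random vectors in $\mathbb R^E$.*

Two features of class D were used. The signs in $D$ must be independent, which requires $\mathrm O(n)$ rather than $\mathrm{SO}(n)$; this is where vortex disorder enters. Also, the matrices are real. For complex matrices the Jacobian would be $|\det(1-aM)|^2$, and (3.4) would fail.

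### 3.2. Haar distributed nodes

We return to the model of Sec. 2.1 and take $b=\varphi$. At a terminal, $\mu_x=0$. At any other node, $\mu_x$ is uniform on the unit sphere, so its squared components $\omega_e$ form a Dirichlet vector with all parameters $\frac12$. Squaring the second equation in (3.2) shows that $z_e=\chi_e^2$ solves the *linear* system

$$
z_e=\begin{cases}\varphi_e^2,& e\text{ leaves a terminal},\\[2pt]
a^2\,\omega_e\sum_{f\in\mathrm{in}(x)}z_f,& e\in\mathrm{out}(x),\ x\text{ not a terminal}.\end{cases} \tag{3.6}
$$

This system describes a random walk in the fixed environment $\omega$. The walk starts on the channel $f$ with weight $\varphi_f^2$, survives each node with probability $a^2$, and stops at the terminals. The number $z_e$ is its expected number of passages through $e$.

The walk reaches a terminal almost surely, and $1-M$ is almost surely invertible. We may therefore let $a\uparrow1$ and find

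$$
\boxed{\ (\psi_e^2)_{e\in E}\overset{d}{=}(z_e)_{e\in E}\ },\qquad 0<a\le1. \tag{3.7}
$$

If the terminals cut every cycle of the graph, (3.7) follows directly by applying the scatterers one after another, as for directed waves [22]. The content of (3.7) is that interference along closed paths does not alter it. On the classical side, the Jacobian in (3.3) corresponds to the determinant in the occupation density of Enriquez and Sabot [23].

Now take two terminals $A$ and $B$. Merging parallel channels gives the Dirichlet environment of Sec. 2.3 with the balanced weights $\alpha_\ell=m_\ell/2$. Let $h(x)$ be the probability, in this environment, that the walk from $x$ hits $B$ before $A$. Thus $h(A)=0$ and $h(B)=1$. Define

$$
C_+=\sum_{\ell^-=A}\gamma_\ell\,h(\ell^+),\qquad 
C_-=\sum_{\ell^-=B}\gamma_\ell\,\big(1-h(\ell^+)\big). \tag{3.8}
$$

Choose $\varphi$ standard Gaussian on $\mathrm{out}(A)$ and zero on $\mathrm{out}(B)$. The variables $\varphi_e^2/2$ are Gamma$(\frac12)$, so (3.7) gives $|t\varphi|^2/2\overset{d}{=}C_+$.

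The same argument applies to $C_-$ and the block $t'$ from $B$ to $A$. The reflection block $r$ at $A$ is square, and $t^{\mathsf T}t=1-r^{\mathsf T}r$, $t't'^{\mathsf T}=1-rr^{\mathsf T}$. Hence $t$ and $t'$ have the same non-zero singular values. Integrating over $\varphi$ yields

$$
\mathbb E\det(1+s\,t^{\mathsf T}t)^{-1/2}=\mathbb E e^{-sC_+}=\mathbb E e^{-sC_-},\qquad s\ge0. \tag{3.9}
$$

### 3.3. Thomson principle

Let $\theta$ be the minimizing flow in (2.3), so that $\operatorname{Var}X=R$. Invariance of $w$ gives

$$
\sum_\ell w_{\ell^-}\gamma_\ell\,\big(h(\ell^+)-h(\ell^-)\big)=0 .
$$

Since $h$ is harmonic away from $A$ and $B$, this reduces to $w_AC_+=w_BC_-$. Together with (2.6), we obtain

$$
u:=\ln\frac{C_+}{C_-}=\ln\frac{w_B}{w_A}=X-\check X. \tag{3.10}
$$

The variables $X$ and $\check X=X-u$ have the same law. It follows that

$$
\mathbb E u=0,\qquad \operatorname{Var}u=2\operatorname{Cov}(u,X),\qquad \operatorname{Var}u\le4R. \tag{3.11}
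$$

To relate the covariance to the conductance, we use a construction of Sabot [20]. For small $\lambda>0$, change the weights to $\alpha_\ell+\lambda\theta_\ell$. The new law $\mathbb P_\lambda$ of the rates has the density

$$
\frac{d\mathbb P_\lambda}{d\mathbb P}=\frac{e^{\lambda X}}{\mathbb E e^{\lambda X}}. \tag{3.12}
$$

Add one link from $B$ to $A$ with weight $\lambda$ and an independent rate $\gamma_*\sim\text{Gamma}(\lambda)$. The enlarged graph is balanced.

We keep the notation $C_\pm$ for the quantities (3.8) without the added link. That link does not change $h$, so the invariant measure of the enlarged graph satisfies $w_AC_+=w_B(C_-+\gamma_*)$. Applying (2.5) to the added link gives

$$
\frac{C_+\,\gamma_*}{C_-+\gamma_*}\sim\text{Gamma}(\lambda)\qquad\text{under }\mathbb P_\lambda. \tag{3.13}
$$

This variable has the same expected logarithm as $\gamma_*$. Hence

$$
\mathbb E_\lambda u=\mathbb E_\lambda\ln\Big(1+\frac{\gamma_*}{C_-}\Big). \tag{3.14}
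$$

We divide by $\lambda$ and let $\lambda\downarrow0$. As shown in Appendix A, the limit is

$$
\operatorname{Cov}(u,X)=\mathbb E\,\Phi(C_-),\qquad 
\Phi(c)=\int_0^\infty e^{-cs}\,\frac{\ln(1+s)}s\,ds. \tag{3.15}
$$

This suggests defining the resistance of the quantum network by

$$
\mathcal R=\frac12\int_0^\infty\det(1+s\,t^{\mathsf T}t)^{-1/2}\,\frac{\ln(1+s)}s\,ds. \tag{3.16}
$$

Combining (3.9), (3.11) and (3.15), we arrive at the main result. *For every network with Haar distributed nodes and any two terminals,*

$$
\boxed{\ \mathbb E\,\mathcal R=\tfrac14\operatorname{Var}u\le R\ }. \tag{3.17}
$$

It remains to express this through $T$. Since $\det(1+s\,t^{\mathsf T}t)\le e^{sT}$, we have $\mathcal R\ge\frac12\Phi(T/2)$. The inequality $\ln(1+s)/s\ge1/(1+s/2)$ and Jensen's inequality give

$$
\Phi(c)\ge \frac1{c+1/2}.
$$

For $c<1$, restricting the integral to $1\le s\le1/c$ gives $\Phi(c)\ge\ln^2(1/c)/(2\mathrm e)$. Using Jensen's and Markov's inequalities, and $4\mathrm e<11$, we conclude that

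$$
\mathbb E\,\frac1{1+T}\le R,\qquad \mathbb E\,T\ge\frac1R-1, \tag{3.18}
$$

$$
\mathbb P(T\le\tau)\le\frac{11\,R}{\ln^2(2/\tau)},\qquad 0<\tau<2. \tag{3.19}
$$

### 3.4. Probability of a small conductance

When $R$ is small, the same construction gives an exponential bound. The minimizing flow is the unit electric current, and no voltage drop across a link exceeds the total voltage $R$. Thus

$$
|\theta_\ell|\le R/\varrho(\alpha_\ell)\le R\,\alpha_\ell .
$$

We choose $\lambda=1/(8R)$. All weights $\alpha_\ell+\lambda\theta_\ell$ are then positive, and (2.7) applies with $\delta=\frac12$.

By (3.13), $C_+$ is at least as large as a Gamma$(\lambda)$ variable under $\mathbb P_\lambda$. Hence $\mathbb E_\lambda e^{-2C_+}\le3^{-\lambda}$. The Cauchy–Schwarz inequality and (3.12) give

$$
\mathbb E e^{-C_+}\le\big(\mathbb E_\lambda e^{-2C_+}\big)^{1/2}\big(\mathbb E e^{\lambda X}\,\mathbb E e^{-\lambda X}\big)^{1/2}
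\le 3^{-\lambda/2}\,e^{2\lambda^2R}\le e^{-1/(30R)} .
$$

By (3.9) with $s=1$, we have $\mathbb E e^{-T/2}\le\mathbb E e^{-C_+}$. Markov's inequality now yields, for every network,

$$
\boxed{\ \mathbb P\Big(T\le\frac1{30R}\Big)\le\exp\Big(-\frac1{60R}\Big)\ }. \tag{3.20}
$$

## 4. Some examples

We apply these formulas to cubic lattices in subsection 4.1, and to the Chalker–Coddington lattice and to wires in subsection 4.2. The wires serve as a check. Subsections 4.3 and 4.4 concern closed systems.

### 4.1. Cubic lattices

Join each pair of nearest neighbours in $\{0,\dots,L\}\times\{1,\dots,L\}^{d-1}$ by two opposite links of $N$ channels each. Merge the faces $x_1=0$ and $x_1=L$ into the terminals $A$ and $B$, dropping the links inside these faces.

The minimizing flow equals $\pm\frac12L^{1-d}$ on the links along and against the first direction, and vanishes elsewhere. Therefore

$$
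R=\frac{L^{2-d}}{\sigma_N},\qquad \sigma_N=\frac2{\varrho(N/2)}>N-1,\qquad \sigma_1=\frac4{\pi^2}. \tag{4.1}
$$

For all $d\ge1$, $N\ge1$ and $L\ge2$, Eqs. (3.18) and (3.20) give

$$
\mathbb E\,T\ge\sigma_NL^{d-2}-1,\qquad 
\mathbb P\Big(T\le\frac{\sigma_NL^{d-2}}{30}\Big)\le\exp\Big(-\frac{\sigma_NL^{d-2}}{60}\Big). \tag{4.2}
$$

For $d\ge3$, the Borel–Cantelli lemma shows that the conductivity is positive:

$$
\liminf_{L\to\infty}L^{2-d}\,T\ge\frac{\sigma_N}{30}\quad\text{almost surely.} \tag{4.3}
$$

This holds already for one channel per link.

For $d=2$, the mean conductance exceeds $N-2$ at every size, while the classical Drude value is $N$. For every $N$, including $N=1$, Eq. (3.19) shows that $\mathbb P(T\le\tau)\to0$ as $\tau\to0$, uniformly in $L$. The two-dimensional network thus remains a conductor on all length scales.

### 4.2. Chalker–Coddington lattice and quantum wires

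Consider the square lattice on a cylinder whose length and circumference both equal an even number $L\ge4$. Merge the two boundary circles into terminals as before. Direct the horizontal bonds towards the even sites and the vertical bonds towards the odd sites, with one channel on each bond. This is the Chalker–Coddington lattice with Haar distributed $\mathrm O(2)$ nodes.

Here $R=\varrho(\frac12)=\pi^2/2$, so

$$
\mathbb P(T\le\tau)\le\frac{55}{\ln^2(2/\tau)},\qquad 0<\tau<2, \tag{4.4}
$$

for every such $L$. Adding channels can only decrease $R$. Hence (4.4) holds for every balanced assignment of directed channels to this lattice with at least one channel per bond. No tuning to a critical point is involved, and the whole family has no insulating phase.

For the wire, $d=1$, the jump process satisfies detailed balance. This gives $u=2X$, so (3.17) is an equality:

$$
\mathbb E\,\mathcal R=L/\sigma_N. \tag{4.5}
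$$

The constant in the Thomson principle therefore cannot be improved. Equation (3.19) shows that $\ln(1/T)$ is typically at most of order $\sqrt L$, in agreement with the known behaviour of class D wires [10].

### 4.3. Extended zero modes

Take a closed network and insert a terminal in the middle of one channel $e$. The scattering matrix is then a number $r=\pm1$.

Any solution of $U\psi=\psi$ solves the open problem with $\varphi=\psi_e$. It is therefore a multiple of the scattering state, and a non-zero solution exists exactly when $r=1$. Changing the sign of the row $e$ of $U$ preserves the Haar measure, flips $r$, and changes no other amplitude. Hence $r$ is a uniform sign, independent of the intensities.

By (3.7), these intensities are distributed as the occupation numbers of an excursion from $e$ to itself. They are thus proportional to the stationary flow of the chain. We conclude that $U$ has a unique zero mode with probability $\frac12$. Conditionally on this event, its normalized intensities satisfy

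$$
(I_x)_x\overset{d}{=}(q_x)_x,\qquad I_x=\frac{\sum_{f\in\mathrm{out}(x)}\psi_f^2}{|\psi|^2}. \tag{4.6}
$$

We now work on the torus $(\mathbb Z/L\mathbb Z)^d$ with the links of subsection 4.1, assuming $L\ge3$ and $dN\ge3$. The following moment estimate is a version of an argument of Sabot [24].

Let $G$ be the mean-zero solution of $-\Delta G=\delta_0-L^{-d}$, and put

$$
\theta_\ell=\tfrac12\big(G(\ell^-)-G(\ell^+)\big).
$$

Then $\operatorname{div}\theta=\delta_0-L^{-d}$ and $\operatorname{Var}X=G(0)/\sigma_N$. The difference $G(\cdot+\mathbf e_i)-G$ is harmonic except at $0$ and $-\mathbf e_i$. At these two points its modulus is $(1-L^{-d})/(2d)$. The maximum principle gives $|\theta_\ell|\le1/(4d)$.

Denote geometric means over the torus by a bar. Since $\bar q\le L^{-d}$, we have $L^dq_0\le q_0/\bar q$. Furthermore,

$$
\frac{w_0}{\bar w}=\frac{q_0}{\bar q}\cdot\frac{\bar\gamma}{\gamma_0}.
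$$

The two factors are independent, and $\mathbb E(\bar\gamma/\gamma_0)^2\ge1$ by Jensen's inequality. We apply (2.6), the Cauchy–Schwarz inequality, and (2.7) with $\lambda=4$ and $\delta=\frac13$. This gives

$$
\mathbb E(L^dq_0)^2\le\mathbb E\,e^{2(\check X-X)}\le\big(\mathbb E e^{4X}\,\mathbb E e^{-4X}\big)^{1/2}\le e^{72\,G(0)/\sigma_N}.
$$

By translation invariance, the inverse participation ratio of the zero mode obeys

$$
\mathbb E\Big[\sum_xI_x^2\ \Big|\ \text{a zero mode exists}\Big]\le L^{-d}\,e^{72\,G(0)/\sigma_N}. \tag{4.7}
$$

For $d\ge3$, the value $G(0)$ is bounded in $L$. The right side is then of order $L^{-d}$, the smallest order possible, and the zero mode is fully extended. For $d=2$ we have $G(0)=(2\pi)^{-1}\ln L+O(1)$, and the bound is of order $L^{-2+36/(\pi\sigma_N)}$.

### 4.4. Density of states

Cut a channel $e$ as before, but keep $a<1$. Let $r_a$ be the outgoing amplitude for $\varphi=1$. By linearity,

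$$
\big[(1-aU)^{-1}\big]_{ee}=\frac1{1-r_a},\qquad |r_a|\le a .
$$

The law of $r_a$ is symmetric, so the expectation equals $\mathbb E(1-r_a^2)^{-1}$. By (3.7), $r_a^2$ is distributed as the generating function, at $a^2$, of the first return time of the walk to $e$.

Let $p_k$ be the probability, averaged over the environment, that the walk started on $e$ is on $e$ after $k$ steps. The renewal equation and a comparison of powers of $a$ give

$$
\mathbb E\,(U^{2k})_{ee}=p_k,\qquad \mathbb E\,(U^{2k+1})_{ee}=0. \tag{4.8}
$$

Both sides depend only on a finite neighbourhood of $e$, so (4.8) also holds on $\mathbb Z^d$.

Sabot [20] proved the following for $d\ge3$. With equal Dirichlet weights $\alpha$, the Green function of the walk at the origin has a finite moment of order $s>0$ exactly when $s<(4d-2)\alpha$. For $\alpha=N/2$ this includes $s=1$. The expected number of returns to $e$ is at most the Green function at the tail of $e$, so $\sum_kp_k<\infty$.

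The averaged spectral measure of $U$ therefore has the continuous density

$$
\nu(\epsilon)=\frac1{2\pi}\Big(1+2\sum_{k\ge1}p_k\cos2k\epsilon\Big),\qquad d\ge3. \tag{4.9}
$$

In particular, the conduction (4.3) takes place at a finite, positive density of states.

## 5. Summary and Conclusions

We derived a projection formula, Eq. (3.5), for networks of real scatterers with arbitrary rotation invariant weights. As in Ref. [16], the weight of the reduced problem is a marginal, here the law of a single column. For Haar distributed nodes, the formula identifies the joint law of all intensities in a zero-energy scattering state with that of the occupation numbers in a Dirichlet environment.

Combining this with Sabot's time reversal led to the Thomson principle (3.17), which holds on every finite network and is sharp for wires. It rules out an insulating phase for the square-lattice networks of Sec. 4. It gives a two-dimensional conductance that never falls more than two units below the Drude value on average. For $d\ge3$ we obtained a positive conductivity, extended zero modes and a continuous density of states. None of the transport bounds requires weak disorder or a channel number that grows with the system size.

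Several questions remain open. Scaling theory predicts that the two-dimensional conductance grows like $\ln L$ [4,6], whereas we proved only that it stays bounded from below. We have no matching upper bound of order $L^{d-2}$ for $d\ge3$. Our transport results concern zero energy and Haar distributed nodes. They do not cover the model of Ref. [8] with fixed node angles and random signs, for which (3.7) is not available.

## Appendix A. The derivation of Eq. (3.15)

Put $\Lambda=1+\sum_\ell|\ln\gamma_\ell|$. Then $\mathbb E e^{c\Lambda}<\infty$ for $c<\min_\ell\alpha_\ell$.

We have $C_+\le\gamma_A$. Following one self-avoiding path $\ell_1,\dots,\ell_k$ from $A$ to $B$ gives $C_+\ge\gamma_{\ell_1}\omega_{\ell_2}\cdots\omega_{\ell_k}$. The same reasoning applies to $C_-$. Hence

$$
|\ln C_+|+|\ln C_-|+|X|\le K\Lambda
$$

with a constant $K$ that depends only on the network. In particular, all logarithms leading to (3.14) are integrable.

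For $0\le\lambda\le\lambda_0$ with $\lambda_0$ small, the density (3.12) and its derivative in $\lambda$ are bounded by a constant times $\Lambda e^{\lambda_0K\Lambda}$. We may therefore differentiate under the expectation. Since $\mathbb E u=0$,

$$
\lim_{\lambda\downarrow0}\lambda^{-1}\,\mathbb E_\lambda u=\operatorname{Cov}(u,X). \tag{A.1}
$$

On the right side of (3.14) we use

$$
\ln\Big(1+\frac yc\Big)=\int_0^\infty(1-e^{-sy})\,e^{-sc}\,\frac{ds}s
$$

and $\mathbb E e^{-s\gamma_*}=(1+s)^{-\lambda}$. The independence of $\gamma_*$ gives

$$
\lambda^{-1}\,\mathbb E_\lambda\ln\Big(1+\frac{\gamma_*}{C_-}\Big)
=\mathbb E\bigg[\frac{e^{\lambda X}}{\mathbb E e^{\lambda X}}\int_0^\infty e^{-sC_-}\,\frac{1-(1+s)^{-\lambda}}{\lambda s}\,ds\bigg]. \tag{A.2}
$$

The last fraction is at most $\ln(1+s)/s$ and converges to it as $\lambda\downarrow0$. Moreover, $\Phi(c)$ is bounded by a constant times $1+\ln^2c$, so $\Phi(C_-)$ is bounded by a constant times $\Lambda^2$. By dominated convergence, (A.2) tends to $\mathbb E\,\Phi(C_-)$. Together with (A.1), this proves Eq. (3.15).
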